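# Von Neumann's inequality on the polydisc does not hold up to a constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct four commuting contractions on a Hilbert space that are not jointly polynomially bounded. This answers a 1976 question of Dixon in the negative for every $d\ge4$, and shows that the polydisc algebra $A(\mathbb D^4)$ contains functions of infinite Schur–Agler norm. We also construct three commuting contractions that are not completely polynomially bounded. Thus the matrix-valued von Neumann inequality holds up to a constant exactly when $d\le2$.

## 1. Introduction

For a scalar or matrix polynomial $p$ in $d$ variables, let $\|p\|_\infty$ be its supremum norm on $\mathbb D^d$, or equivalently on $\mathbb T^d$. Let $K_d(n)$ be the least constant such that

$$\|p(T_1,\dots,T_d)\|\le K_d(n)\,\|p\|_\infty$$

for all commuting Hilbert space contractions $T_1,\dots,T_d$ and all scalar polynomials of degree at most $n$. Put $K_d=\sup_nK_d(n)$. Define $K_d^{\rm cb}$ in the same way, allowing matrix coefficients of any size.

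### Previous results

The theorems of von Neumann [14], Sz.-Nagy and Andô [1] give $K_d=K_d^{\rm cb}=1$ for $d\le2$. Parrott's example [10] gives $K_3^{\rm cb}>1$. Kaijser–Varopoulos [13] and Crabb–Davie [4] showed that $K_3>1$.

Whether $K_d$ is finite for a fixed $d\ge3$ is a question going back to Dixon [5]. It is discussed in [11, Ch. 5], [12, Ch. 1] and [2]. Hartz and Wang [8] record it in 2026 as open for all $d\ge3$.

The known lower bounds, due to Varopoulos [13], Dixon [5] and others, tend to infinity only when the number of variables does. The best upper bounds for fixed $d\geq 3$ are in Hartz [7]:

$$K_d(n)\lesssim_d(\log(n+1))^{d-2},$$

with exponent $d-3$ for homogeneous polynomials. I know of no earlier proof that even $K_d^{\rm cb}$ is infinite for some $d$.

### New results

**Theorem A.** *For every integer $r\ge2$ there are four commuting contractions $T_1,\dots,T_4$ on a finite-dimensional Hilbert space and a scalar polynomial $p$ with*

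$$\|p\|_\infty\le4,\qquad \|p(T)\|\ge\frac{\sqrt r}{10}.$$

*The $T_i$ are nilpotent partial isometries, and $\log\deg p=O(r^3\log r)$.*

**Theorem B.** *For every integer $r\ge2$ there are three commuting contractions $T_1,T_2,T_3$ on a finite-dimensional Hilbert space and a matrix polynomial $P$ with*

$$\|P\|_\infty\le\pi,\qquad \|P(T)\|\ge\frac{\log r-1}{10}.$$

Hence $K_d=\infty$ for all $d\ge4$, and $K_d^{\rm cb}=\infty$ for all $d\ge3$. The matrix-valued problem is therefore settled for every $d$. The scalar problem is settled for every $d$ except $d=3$, which this paper does not decide.

Recall that the Schur–Agler norm of a holomorphic function $f$ on $\mathbb D^d$ is $\sup\|f(S)\|$, taken over commuting $d$-tuples $S$ of strict contractions.

**Corollary C.**

1. *There are four commuting contractions on a separable Hilbert space with $\sup\{\|p(T)\|:\|p\|_\infty\le1\}=\infty$.*
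2. *For $d\ge4$, some function in $A(\mathbb D^d)$ has infinite Schur–Agler norm.*
3. *For $d\ge4$ there is $c_d>0$ such that, for all large $n$,*
$$K_d(n)\ge c_d\left(\frac{\log n}{\log\log n}\right)^{\lfloor d/4\rfloor/6}.$$
*So Hartz's polylogarithmic bound is optimal apart from its exponent.*
4. *For $d\ge5$, no constant works even for homogeneous polynomials.*
5. *There are three commuting contractions that are not jointly similar to any triple having a commuting unitary dilation.*

### Method

One step, clearing denominators, echoes the device by which Duncan and Peters [6] identify the C\*-envelope of the tensor algebra of an abelian semigroup action. They work over the enveloping group, where the semigroup acts by unitaries. They then return to the semigroup algebra by multiplying by one semigroup element, which clears all denominators and does not change the norm.

We work with $\mathbb N^d\subset\mathbb Z^d$ separately at many scales. At each scale we use nonnegative Laurent polynomials in the smaller scales as cutoffs, and clear their denominators by a monomial too small to disturb that scale. In Theorem A each scale has its own unitary model. These models agree where they overlap, so they glue to a tuple of contractions, although they have no common unitary model. No theorem of [6] is needed.

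The other ingredients are classical. We use Riesz products, the lacunary transference of martingales to the circle (as in [3]), and the triangular truncation of the Hilbert matrix [9]. Describing a cyclic tuple by an inner product on polynomials goes back to Agler and is developed in [8].

## 2. Preliminaries

Integrals with no measure indicated are taken with respect to normalized Haar measure. A trigonometric polynomial has degree at most $D$ if all its exponents lie in $[-D,D]$. The Fejér kernel is

$$F_M(w)=\sum_{|k|<M}\Big(1-\frac{|k|}M\Big)w^k=\frac1M\Big|\sum_{k=0}^{M-1}w^k\Big|^2\qquad(w\in\mathbb T).$$

If $g$ has degree at most $D\le M$ and $|g|\le1$, then

$$\|g*F_M-g\|_\infty\le\sum_{|k|\le D}\frac{|k|}M=\frac{D(D+1)}M.\tag{1}$$

**Lemma 1.** *Let $N\ge8$ be an integer, let $s_1,\dots,s_m$ be integers with $|s_l|\le N/8$, and put $s=\sum_ls_lN^l$.*

- (a) *$\big|\sum_{l<j}s_lN^l\big|\le N^j/4$ for $1\le j\le m+1$.*
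- (b) *If $|s|\le3N^j$, then $s_l=0$ for all $l>j$. If $|s|\le\frac32N^j$, then also $|s_j|\le1$.*
- (c) *If $s=0$, then every $s_l$ is $0$.*

*Proof.* For (a), the sum is at most $(N/8)\cdot2N^{j-1}$ in modulus. If $k$ is the largest index with $s_k\ne0$, then (a) gives $|s|\ge(|s_k|-\frac14)N^k$. This implies (b) and (c). ∎

Let $g_1,\dots,g_m$ be trigonometric polynomials on $\mathbb T^2$ of degree at most $N/8$ in each variable. Expanding the product and using (c) in each variable gives

$$\int_{\mathbb T^2}\prod_{l=1}^mg_l\big(u^{N^l},v^{N^{m+1-l}}\big)=\prod_{l=1}^m\int_{\mathbb T^2}g_l.\tag{2}$$

This includes the case where the $g_l$ depend only on the first variable.

## 3. Four contractions: proof of Theorem A

### 3.1. Gluing unitary models

Let $\mathcal P_{n,k}$ be the space of polynomials in $u,v$ of degree at most $n$ in $u$ and at most $k$ in $v$.

**Lemma 2.** *Let $(n_j,k_j)$, $1\le j\le m$, be distinct pairs of nonnegative integers. Let $W_j\ge0$ be trigonometric polynomials on $\mathbb T^2$ with integral $1$. Suppose that, for all $i,j$,*

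$$\widehat W_i(s,t)=\widehat W_j(s,t)\quad\text{whenever }|s|\le\min(n_i,n_j),\ |t|\le\min(k_i,k_j).\tag{3}$$

*Then there are commuting nilpotent partial isometries $T_1,\dots,T_4$ on a finite-dimensional Hilbert space, and a unit vector $\xi$, with the following property. For any $\psi_j\in\mathcal P_{n_j,k_j}$, the polynomial*

$$p(z)=\sum_{j=1}^mz_2^{n_j}z_4^{k_j}\,\psi_j(z_1/z_2,\,z_3/z_4)\tag{4}$$

*satisfies $\|p(T)\xi\|^2=\sum_j\int|\psi_j|^2W_j$.*

*Proof.* Let $\Lambda$ be the set of pairs $(n,k)$ of nonnegative integers such that $n\le n_j$ and $k\le k_j$ for some $j$. For $(n,k)\in\Lambda$, let $H_{n,k}$ be a copy of $\mathcal P_{n,k}$ with norm

$$\|\psi\|^2=\int|\psi|^2W_j,$$

where $j$ is any such index. The exponents $(s,t)$ of $|\psi|^2$ satisfy $|s|\le n$ and $|t|\le k$, so by (3) the choice of $j$ does not matter. This is a norm because $W_j>0$ almost everywhere.

On the orthogonal sum $H=\bigoplus_{(n,k)\in\Lambda}H_{n,k}$ define, for $\psi\in H_{n,k}$,

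$$T_1\psi=u\psi\in H_{n+1,k},\qquad T_2\psi=\psi\in H_{n+1,k},$$
$$T_3\psi=v\psi\in H_{n,k+1},\qquad T_4\psi=\psi\in H_{n,k+1}.$$

The value is $0$ if the target index is outside $\Lambda$.

If the target index lies in $\Lambda$, one weight $W_j$ computes both norms, so the map is isometric on $H_{n,k}$. Each $T_i$ sends different summands into different summands. Hence it is a partial isometry, and it is clearly nilpotent.

The set $\Lambda$ is closed under decreasing either coordinate. So $T_iT_{i'}\psi$ is $0$ if its final index is outside $\Lambda$, and otherwise it is $\psi$ times the two corresponding multipliers. Thus the $T_i$ commute.

Take $\xi=1\in H_{0,0}$. For $(n,k)\in\Lambda$, $0\le s\le n$ and $0\le t\le k$, we have

$$T_1^sT_2^{n-s}T_3^tT_4^{k-t}\xi=u^sv^t\in H_{n,k}.$$

Therefore $p(T)\xi$ is the orthogonal sum of the vectors $\psi_j\in H_{n_j,k_j}$. ∎

### 3.2. One scale

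Fix $r\ge2$ and put

$$m=r^3,\qquad\rho=r^{-2},\qquad M=20r^{11},\qquad N=16M.$$

For $u\in\mathbb T$ let $x(u)=|1-u|^2/4=(2-u-\bar u)/4\in[0,1]$. Define

$$a(u)=\big(1-(x(u)-\rho)^2\big)^{r^4},\qquad b(v)=1-\frac{x(v)}r,\qquad f(u,v)=\frac{(1-u)(1-v)^2}8.$$

The trigonometric polynomials $a$ and $b$ take values in $[0,1]$ and have degrees $2r^4$ and $1$. Also $|f(u,v)|=x(u)^{1/2}x(v)$. We claim that

$$|f(u,v)|\le2\big(1-a(u)\big)+2\big(1-b(v)\big)\qquad\text{on }\mathbb T^2.\tag{5}$$

If $x(u)\le2\rho$, then $|f|\le\sqrt2\,x(v)/r=\sqrt2\,(1-b(v))$. If $x(u)>2\rho$, then $a(u)\le(1-r^{-4})^{r^4}<\frac12$, so $2(1-a(u))\ge1\ge|f|$. This proves (5).

Choose $\zeta\in\mathbb T$ with $\operatorname{Re}\zeta=1-2\rho$, so that $x(\zeta)=x(\bar\zeta)=\rho$. Consider the probability measures

$$\alpha=\tfrac12(\delta_\zeta+\delta_{\bar\zeta}),\qquad\beta=(1-\rho)\delta_1+\rho\,\delta_{-1},\qquad\gamma=(1-\rho)\delta_{(1,1)}+\rho\,\delta_{(-1,-1)}.$$

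Both marginals of $\gamma$ equal $\beta$. The measures $\alpha$ and $\beta$ have the same moments of orders $0$ and $\pm1$, although $\alpha$ lives near $1$ and $\beta$ charges $-1$. The construction rests on this fact.

Smooth these measures by setting

$$A=\alpha*F_M,\qquad B=\beta*F_M,\qquad G=\gamma*(F_M\otimes F_M).$$

These are nonnegative trigonometric polynomials with integral $1$ and degree less than $M$ in each variable. They satisfy

$$\widehat G(s,0)=\widehat A(s)\quad(|s|\le1),\qquad\widehat G(0,t)=\widehat B(t)\quad(t\in\mathbb Z).\tag{6}$$

We have $\int a^2\,d\alpha=1$ and $\int b^2\,d\beta\ge1-2\rho/r=1-2/m$. By (1), smoothing changes each of these integrals by at most $20r^8/M=1/m$. Also $G(u,v)\ge\rho F_M(-u)F_M(-v)$ and $|f|^2=x(u)x(v)^2$, so (1) gives $\int|f|^2G\ge\rho(1-2/M)(1-6/M)$. Hence

$$\int a^2A\ge1-\frac3m,\qquad\int b^2B\ge1-\frac3m,\qquad\int|f|^2G\ge\frac\rho2.\tag{7}$$

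### 3.3. Many scales

For $1\le l\le m$ write $u_l=u^{N^l}$ and $v_l=v^{N^{m+1-l}}$. The scales in $u$ and $v$ run in opposite directions. For $1\le j\le m$ put

$$W_j(u,v)=\prod_{l<j}A(u_l)\cdot G(u_j,v_j)\cdot\prod_{l>j}B(v_l),$$

$$\varphi_j(u,v)=\prod_{l<j}a(u_l)\cdot f(u_j,v_j)\cdot\prod_{l>j}b(v_l),$$

$$n_j=\tfrac32N^j,\qquad k_j=3N^{m+1-j}.$$

Then $W_j\ge0$, and $\int W_j=1$ by (2).

**Lemma 3.** *The weights $W_j$ satisfy* (3).

*Proof.* Let $i<j$, so that $\min(n_i,n_j)=n_i$ and $\min(k_i,k_j)=k_j$. Expand $W_i$ and $W_j$ into terms $\prod_lu_l^{s_l}v_l^{t_l}$ with $|s_l|,|t_l|<M$. Such a term equals $u^sv^t$, where

$$s=\sum_ls_lN^l,\qquad t=\sum_lt_lN^{m+1-l}.$$

Suppose $|s|\le n_i$ and $|t|\le k_j$. By Lemma 1(b),

$$s_l=0\ \ (l>i),\qquad|s_i|\le1,\qquad t_l=0\ \ (l<j).$$

Since $\widehat A(0)=\widehat B(0)=1$, the coefficients of this term in $W_i$ and $W_j$ are, respectively,

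$$\prod_{l<i}\widehat A(s_l)\cdot\widehat G(s_i,0)\cdot\prod_{l\ge j}\widehat B(t_l)\qquad\text{and}\qquad\prod_{l\le i}\widehat A(s_l)\cdot\widehat G(0,t_j)\cdot\prod_{l>j}\widehat B(t_l).$$

They are equal by (6). ∎

**Lemma 4.** *We have $\sum_j|\varphi_j|\le4$ on $\mathbb T^2$, and $\sum_j\int|\varphi_j|^2W_j\ge r/100$.*

*Proof.* Write $a_l=a(u_l)$ and $b_l=b(v_l)$. These numbers lie in $[0,1]$, so (5) gives

$$\sum_j|\varphi_j|\le2\sum_j(1-a_j)\prod_{l<j}a_l+2\sum_j(1-b_j)\prod_{l>j}b_l.$$

The two sums telescope to $1-\prod_la_l$ and $1-\prod_lb_l$. This proves the first claim.

The functions $a^2A$, $b^2B$ and $|f|^2G$ have degree at most $2M=N/8$ in each variable. By (2) and (7),

$$\int|\varphi_j|^2W_j=\Big(\int a^2A\Big)^{j-1}\Big(\int|f|^2G\Big)\Big(\int b^2B\Big)^{m-j}\ge\frac\rho2\Big(1-\frac3m\Big)^m.$$

Since $m\ge8$, we have $(1-3/m)^m\ge(5/8)^8>1/50$. Summing over $j$ gives at least $m\rho/100=r/100$. ∎

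### 3.4. Clearing denominators

By Lemma 1(a), the exponents of $u$ in $\varphi_j$ lie in $[-\frac14N^j,\frac54N^j]$. The exponents of $v$ lie in $[-\frac14N^{m+1-j},\frac94N^{m+1-j}]$. Therefore

$$\psi_j=u^{N^j/4}\,v^{N^{m+1-j}/4}\,\varphi_j$$

belongs to $\mathcal P_{n_j,k_j}$, and $|\psi_j|=|\varphi_j|$ on $\mathbb T^2$.

Define $p$ by (4), and take $T$ and $\xi$ from Lemmas 2 and 3. By Lemma 4,

$$\|p\|_\infty\le\sup_{\mathbb T^2}\sum_j|\varphi_j|\le4,\qquad\|p(T)\xi\|^2=\sum_j\int|\varphi_j|^2W_j\ge\frac r{100}.$$

Finally, $\deg p\le5N^m=5(320r^{11})^{r^3}$. This proves Theorem A. ∎

## 4. Three contractions: proof of Theorem B

The notation of this section is independent of Section 3. Fix $r\ge2$ and put

$$m=q=2r,\qquad N=16q,\qquad D_j=(q-1)\sum_{l=1}^jN^l\quad(0\le j\le m).$$

Thus $D_0=0$, and $D_j\le N^{j+1}/4$ by Lemma 1(a).

A *node* is a word $c=(c_1,\dots,c_j)$ of $q$-th roots of unity, of length $|c|=j\in\{0,\dots,m\}$. A *leaf* is a node of length $m$. Two nodes are *comparable* if one is a prefix of the other. In that case $c\vee c'$ denotes the longer one.

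Order the leaves lexicographically and identify them with $1,\dots,L$, where $L=q^m$. The leaves extending a node $c$ form an interval $[s_c,t_c]$. Let $\ell(s,t)$ be the length of the longest common prefix of the leaves $s$ and $t$. Then $\ell(s_c,t_c)=|c|$, and $\ell(s,t)$ does not decrease when the interval between $s$ and $t$ shrinks.

### 4.1. Functions attached to the tree

Put

$$E(w)=\frac1q\sum_{n=0}^{q-1}w^n,\qquad\chi(w)=\frac{2+w+w^{-1}}4,\qquad\theta(w)=2w-w^2.$$

On $\mathbb T$ we have $0\le\chi\le1$ and

$$|E|^2=\frac{F_q}q,\qquad\sum_{\varepsilon^q=1}|E(\varepsilon w)|^2=1,\qquad|\theta(w)-1|=|1-w|^2=4\big(1-\chi(w)\big).\tag{8}$$

For a node $c$ and a leaf $\omega$, define

$$e_c(z)=\prod_{l\le|c|}E\big(c_lz^{N^l}\big),\qquad f_\omega(z)=\frac15\sum_{l=1}^m(-1)^{l-1}\,\theta\big(\omega_lz^{N^l}\big)\prod_{k<l}\chi\big(\omega_kz^{N^k}\big).$$

The polynomial $e_c$ has degree $D_{|c|}$. By (8), $\sum_{|c|=j}|e_c|^2=1$ on $\mathbb T$ for each $j$.

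**Lemma 5.**

- (a) *Each $f_\omega$ is a polynomial with $\|f_\omega\|_\infty\le1$.*
- (b) *For leaves $s,t$, every exponent of $f_s-f_t$ exceeds $2D_{\ell(s,t)}$.*
- (c) *If the leaf $\omega$ extends a node $c$ of length $j$, then $\int f_\omega|e_c|^2=q^{-j}\sigma_j$, where*
$$\sigma_j=\frac{1-(-\lambda)^j}{5(1+\lambda)},\qquad\lambda=1-\frac1{2q}.$$

*Proof.* Since $\theta(0)=0$, the factor $\theta(\omega_lz^{N^l})$ clears the denominators of the other factors in the $l$-th summand. Indeed, by Lemma 1(a) every exponent of that summand is at least $\frac34N^l$. So $f_\omega$ is a polynomial.

With $\ell=\ell(s,t)$, the first $\ell$ summands of $f_s$ and $f_t$ coincide. The remaining exponents are at least $\frac34N^{\ell+1}>2D_\ell$. This proves (b).

Fix $z\in\mathbb T$ and put $R_l=\prod_{k\le l}\chi(\omega_kz^{N^k})$. Then $1=R_0\ge R_1\ge\dots\ge0$. By (8),

$$5|f_\omega(z)|\le\Big|\sum_l(-1)^{l-1}R_{l-1}\Big|+4\sum_l(R_{l-1}-R_l)\le5.$$

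This proves (a).

For (c), multiply each summand of $f_\omega$ by $|e_c|^2=q^{-j}\prod_{l\le j}F_q(\omega_lz^{N^l})$ and apply (2). The degree at each scale is at most $q+1\le N/8$. Summands with $l>j$ contribute $0$, because $\int\theta=0$. For $l\le j$ we use

$$\int\chi F_q=\lambda,\qquad\int\theta F_q=2\Big(1-\frac1q\Big)-\Big(1-\frac2q\Big)=1.$$

The total is $\frac15q^{-j}\sum_{l=1}^j(-\lambda)^{l-1}=q^{-j}\sigma_j$. ∎

### 4.2. The operators

For integers $a\le b$, let $\mathcal M[a,b]=\operatorname{span}\{z^n:a\le n\le b\}\subset L^2(\mathbb T)$. If $a'\le a$, $b'\le b$ and $g$ is a polynomial, let

$$[g]:\mathcal M[a,b]\to\mathcal M[a',b']$$

be multiplication by $g$ followed by deletion of all exponents above $b'$. Then $\|[g]\|\le\|g\|_\infty$. Multiplication by a polynomial never lowers exponents, so such maps compose by the rule

$$[g'][g]=[g'g].\tag{9}$$

Let $H=\bigoplus_{1\le s,t\le L}H_{s,t}$, where

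$$H_{s,t}=\begin{cases}\mathcal M[-D_{\ell(s,t)},\,D_m],&s\le t,\\ \mathcal M[-D_m,\,D_{\ell(s,t)}],&s>t.\end{cases}$$

Consider a step from $(s,t)$ to $(s+1,t)$ or to $(s,t-1)$. If $s<t$, the interval between the two leaves shrinks, so $\ell$ does not decrease. If $s\ge t$, the interval grows, so $\ell$ does not increase. Since $\ell(s,s)=m$, in all cases neither endpoint of the range of exponents increases. We may therefore define three operators.

- $T_1:H_{s,t}\to H_{s+1,t}$ is $[f_s]$ if $s=t$, and $[1]$ otherwise.
- $T_2:H_{s,t}\to H_{s,t-1}$ is $[f_s]$ if $s=t$, and $[1]$ otherwise.
- $T_3:H_{s,t}\to H_{s,t}$ is $[z]$.

A map is $0$ if its target index is outside $\{1,\dots,L\}^2$. Each $T_i$ sends different summands contractively into different summands, so it is a contraction. By (9), $T_3$ commutes with $T_1$ and $T_2$.

We check that $T_1T_2=T_2T_1$ on $H_{s,t}$. Both sides vanish if $s=L$ or $t=1$. Otherwise there are three cases.

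- If $t-s\notin\{0,1\}$, both products are $[1]$.
- If $t=s$, both are $[f_s]$.
- If $t=s+1$, the products are $[f_s]$ and $[f_{s+1}]$, as maps from $\mathcal M[-D_\ell,D_m]$ to $\mathcal M[-D_m,D_\ell]$ with $\ell=\ell(s,s+1)$. By Lemma 5(b), multiplication by $f_s-f_{s+1}$ moves every exponent that is at least $-D_\ell$ above $D_\ell$. So the two maps agree.

Now let $c,c'$ be comparable nodes of length less than $m$, and let $\omega$ be a leaf extending $c\vee c'$. Then $\omega\in[s_c,t_c]\cap[s_{c'},t_{c'}]$. So there is a path of steps from $(s_c,t_c)$ through $(\omega,\omega)$ to $(t_{c'},s_{c'})$, and it crosses the diagonal only at $(\omega,\omega)$. Hence

$$T_1^{\,t_{c'}-s_c}\,T_2^{\,t_c-s_{c'}}=[f_\omega]\quad\text{as a map }H_{s_c,t_c}\to H_{t_{c'},s_{c'}}.\tag{10}$$

### 4.3. The matrix polynomial

For $z\in\mathbb T$, let $V_j(z)$ be the matrix with rows indexed by leaves, columns indexed by nodes of length $j$, and entries

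$$V_j(z)_{\omega,c}=\begin{cases}\prod_{l>j}E(\omega_lz^{N^l}),&\omega\text{ extends }c,\\0,&\text{otherwise.}\end{cases}$$

By (8), $V_j(z)$ is an isometry.

For nodes with $|c|=i$ and $|c'|=k\ne i$, let $Q_{c'c}(z)$ be the $(c',c)$ entry of $V_k(z)^*V_i(z)$. It vanishes unless $c$ and $c'$ are comparable. For comparable nodes, (8) gives

$$Q_{c'c}(z)=\prod_{i<l\le k}E\big(c'_lz^{N^l}\big)\quad(i<k),\qquad Q_{c'c}(z)=\prod_{k<l\le i}\overline{E\big(c_lz^{N^l}\big)}\quad(i>k).$$

In both cases $z^{D_i}Q_{c'c}(z)$ is a polynomial, and

$$\overline{e_{c'}}\,Q_{c'c}\,e_c=|e_{c\vee c'}|^2\quad\text{on }\mathbb T.\tag{11}$$

For $0\le\mu,\nu<r$, put $\kappa_{\nu\mu}=1/(\nu-\mu)$ if $\nu\ne\mu$, and $\kappa_{\mu\mu}=0$. Hilbert's inequality says that the matrix $\kappa$ has norm at most $\pi$.

The columns of $P$ are indexed by the nodes $c$ of even length $2\mu$, and its rows by the nodes $c'$ of odd length $2\nu+1$, where $0\le\mu,\nu<r$. For comparable $c,c'$ put

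$$P_{c'c}(z_1,z_2,z_3)=\kappa_{\nu\mu}\,z_1^{\,t_{c'}-s_c}\,z_2^{\,t_c-s_{c'}}\,z_3^{D_{2\mu}}\,Q_{c'c}(z_3).$$

All other entries are $0$. Every entry is a polynomial. One may add zero columns to make $P$ square.

On $\mathbb T^3$, the monomial in this formula is a unimodular function of $c'$ times a unimodular function of $c$. So $P(z_1,z_2,z_3)$ has the same norm as the block matrix

$$\big[\kappa_{\nu\mu}V_{2\nu+1}^*V_{2\mu}\big]_{\nu,\mu}=\Big(\bigoplus_\nu V_{2\nu+1}\Big)^*(\kappa\otimes I)\Big(\bigoplus_\mu V_{2\mu}\Big),$$

evaluated at $z_3$. Hence $\|P\|_\infty\le\pi$.

### 4.4. The lower bound

For each column index $c$ and row index $c'$, put

$$h_c=z^{-D_{|c|}}e_c\in H_{s_c,t_c},\qquad g_{c'}=e_{c'}\in H_{t_{c'},s_{c'}}.$$

Their exponents lie in $[-D_{|c|},0]$ and $[0,D_{|c'|}]$, so they belong to the stated spaces. Since $\sum_{|c|=j}|e_c|^2=1$, the vectors $h=(h_c)$ and $g=(g_{c'})$ satisfy $\|h\|^2=\|g\|^2=r$.

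Let $c,c'$ be comparable, of lengths $2\mu$ and $2\nu+1$. Put $j=\max(2\mu,2\nu+1)$, and let $\omega$ be a leaf extending $c\vee c'$. By (9), (10), (11) and Lemma 5(c),

$$\langle P_{c'c}(T)h_c,g_{c'}\rangle=\kappa_{\nu\mu}\int f_\omega\,Q_{c'c}\,e_c\,\overline{e_{c'}}=\kappa_{\nu\mu}\,q^{-j}\sigma_j.$$

There are exactly $q^j$ comparable pairs with these lengths. Therefore

$$\langle P(T)h,g\rangle=\sum_{\mu\ne\nu}\frac{\sigma_{\max(2\mu,2\nu+1)}}{\nu-\mu}.$$

The constant part of $\sigma_j$ contributes $0$, because $\kappa$ is antisymmetric. The index $\max(2\mu,2\nu+1)$ is odd when $\nu>\mu$ and even when $\nu<\mu$. Also $\lambda^j\ge1-j/(2q)\ge\frac12$ for $j\le m$. Thus

$$\langle P(T)h,g\rangle=\frac1{5(1+\lambda)}\sum_{\mu\ne\nu}\frac{\lambda^{\max(2\mu,2\nu+1)}}{|\nu-\mu|}\ge\frac1{10}\sum_{n=1}^{r}\frac{r-n}n\ge\frac r{10}(\log r-1).$$

Dividing by $\|h\|\,\|g\|=r$ proves Theorem B. ∎

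## 5. Proof of Corollary C

(1) Take the direct sum over $r$ of the quadruples in Theorem A.

(2) For each commuting tuple $S$ of strict contractions, $f\mapsto f(S)$ is a bounded linear map on $A(\mathbb D^d)$. Take $S=(\tau T_1,\dots,\tau T_4,0,\dots,0)$, with $T$ from Theorem A and $\tau<1$ close to $1$. The norms of these maps are unbounded as $r\to\infty$. The uniform boundedness principle gives $f\in A(\mathbb D^d)$ with $\sup_S\|f(S)\|=\infty$.

(3) Let $k=\lfloor d/4\rfloor$. Take the product of $k$ copies of the polynomial of Theorem A in disjoint sets of variables. Let $k$ copies of the quadruple act on separate tensor factors, and set any remaining operators equal to $0$. The ratio of operator norm to supremum norm is at least $(\sqrt r/40)^k$, and the logarithm of the degree is $O_d(r^3\log r)$. For large $n$, the degree is therefore at most $n$ for some $r$ with $r^3\gtrsim_d\log n/\log\log n$. The bound follows.

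(4) If $p$ in Theorem A has degree $n$, use the homogeneous polynomial $z_5^n\,p(z_1/z_5,\dots,z_4/z_5)$ and take $T_5=I$.

(5) Let $T$ be the direct sum over $r$ of the triples in Theorem B. Suppose $(S^{-1}T_iS)_{i=1}^3$ had a commuting unitary dilation. Then $\|P(T)\|\le\|S\|\,\|S^{-1}\|\,\|P\|_\infty$ for every matrix polynomial $P$, which contradicts Theorem B. ∎
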